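# The Singer conjecture for Kähler manifolds with linear fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an aspherical compact Kähler manifold whose fundamental group is linear over some field has vanishing $L^2$-Betti numbers outside the middle degree. We also prove that $(-1)^{n-p}\chi(X,\Omega^p_X)\ge 0$ for every compact Kähler $n$-fold $X$ with a large linear representation. The proof combines the $L^2$-method of Deng and Hao for $\bar\partial+\theta$ with a Morse–Novikov inequality for non-archimedean local systems.

## 1. Introduction

The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle degree. For a compact Kähler manifold $X$ of complex dimension $n$, the best previous results known to me are the following.

* The vanishing holds if the Kähler form has a bounded primitive on the universal cover (Gromov [Gro]), or one of linear growth (Cao–Xavier [CX], Jost–Zuo [JZ]). Eyssidieux [E1] extended Gromov's method in connection with period maps.
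* For residually finite $\pi_1(X)$, it holds for projective manifolds with semismall Albanese map (Di Cerbo–Lombardi [DL]). It is also known for aspherical Kähler surfaces; see [ADL].
* For projective $X$ with a large linear representation, Deng and Wang [DW1], extending Arapura–Wang [AW], proved that perverse sheaves have nonnegative Euler characteristic. In particular $(-1)^n\chi_{\rm top}(X)\ge0$.
* For projective $X$ with a generically large complex representation, Deng and Wang [DW2] proved $L^2$-vanishing in bidegrees $(p,0)$ with $p<n$ and $(n,q)$ with $q>0$. In particular $\chi(X,K_X)\ge0$.

Thus, for general linear groups, Euler characteristics and the boundary of the Hodge diamond were understood. We prove the full vanishing.

**Theorem A.** *Let $X$ be an aspherical compact Kähler $n$-fold such that $\pi_1(X)$ embeds in $GL_r$ of some field. Then $b^{(2)}_k(\widetilde X)=0$ for $k\ne n$.*

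For any connected compact Kähler $n$-fold $X$, let $\Gamma$ be the image of $\pi_1(X)$ in its profinite completion, and let $X_\Gamma$ be the corresponding cover. By Malcev's theorem, every linear representation of $\pi_1(X)$ factors through $\Gamma$.

Call an irreducible subvariety $Z\subset X$ **visible** if some finite-dimensional representation of $\pi_1(X)$, over some field, has infinite image on the fundamental group of a resolution of $Z$. A representation is **large** if it has this property for every $Z$ of positive dimension.

**Theorem B.** *Let $\mu:X\to S$ be a holomorphic map that contracts every non-visible subvariety to a point. Then*
$$b_k^{(2)}(X_\Gamma)=0\qquad\text{for }|k-n|>\dim(X\times_SX)-n .$$
*In particular, if all positive-dimensional subvarieties are visible, then $b_k^{(2)}(X_\Gamma)=0$ for $k\neq n$.*

**Corollary C.** *If a compact Kähler $n$-fold $X$ has a large representation over some field, then*
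$$(-1)^{n-p}\chi(X,\Omega^p_X)\ge0\quad\text{for all }p,\qquad (-1)^n\chi_{\rm top}(X)\ge|\operatorname{sign}(X)|.$$

The first inequalities were conjectured for aspherical $X$ by Arapura, Maxim and Wang [AMW]. Taking $\mu$ to be the Albanese map in Theorem B recovers the result of [DL] quoted above.

These results follow from a statement suited to induction. Given a holomorphic map $Y\to X$, we define visibility of subvarieties of $Y$ in the same way, still using representations of $\pi_1(X)$. We write $\beta_k(U;\Gamma)$ for the $L^2$-Betti numbers of the pullback of $X_\Gamma$ to $U\subset Y$.

**Theorem D.** *Let $Y\to X$ be a holomorphic map of connected compact Kähler manifolds, $U\subset Y$ a nonempty Zariski open set, and $c\ge0$ an integer. Suppose that every irreducible subvariety of dimension $>c$ meeting $U$ is visible. Then $\beta_k(U;\Gamma)=0$ for $k<\dim Y-c$.*

**Method.** We fibre an open part of $Y$ over a base that carries either a generically immersive period map or a non-archimedean pluriharmonic norm. This dichotomy comes from work on the Shafarevich conjecture [E2] and is also used in [DW1]. We then need vanishing on the *open* base, with coefficients in the cohomology of the fibres.

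In the first case (§3) we use the key idea of Deng and Hao [DH]. They perturb the harmonic metric by logarithmic weights, build a complete Kähler metric from the curvature, and solve the $(\bar\partial+\theta)$-equation. This avoids all fine asymptotics of the Hodge metric. We replace their positive line bundle by a Busemann function on the covering space, in the spirit of [E1].

In the second case (§4) we twist by high tensor powers of the representation, which does not change normalized $L^2$-Betti numbers [BJ], and then apply Morse theory.

**Conventions.** A Zariski open set is the complement of a closed analytic subset. In a compact manifold, such a set has the homotopy type of a finite complex. Subvarieties and finite ramified covers of compact Kähler manifolds have Kähler resolutions. We write $h^k=\dim H^k$, and "VHS" means polarized complex variation of Hodge structure.

## 2. Approximation

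Let $M$ have the homotopy type of a finite complex, let $\pi_1(M)\to\Gamma$ be a homomorphism to a countable residually finite group, and let $L$ be a $\mathbb Q$-local system of finite rank. Choose a decreasing chain of finite-index normal subgroups $\Gamma_i$ with trivial intersection. By Lück's theorem [Lü], the limit
$$\beta_k(M,L;\Gamma)=\lim_i\frac{h^k(M,L\otimes\mathbb Q[\Gamma/\Gamma_i])}{[\Gamma:\Gamma_i]}$$
exists and equals the von Neumann dimension of the reduced cohomology with coefficients in $L\otimes\ell^2\Gamma$. In particular it is independent of the chain. It does not change if $\Gamma$ is replaced by a subgroup containing the image of $\pi_1(M)$.

We omit $L$ when $L=\mathbb Q$. For a Zariski open set $U$ in a compact complex $n$-fold, we define $\beta^c_k$ in the same way using compact supports. Poincaré duality gives $\beta_k^c(U;\Gamma)=\beta_{2n-k}(U;\Gamma)$.

**Lemma 2.1.** *Let $s:U\to B$ be a locally trivial fibration with connected fibre $F$, all three spaces having finite homotopy type. Let $\pi_1(U)\to\Gamma\to\Lambda$ be homomorphisms to countable residually finite groups whose composite factors through $\pi_1(B)$. Suppose that*

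1. *$\beta_q(F;\Gamma)=0$ for $q<e$;*
2. *$\beta_p(B,R^qs_*\mathbb Q[Q];\Lambda)=0$ for $p<d$, all $q$, and all finite quotients $Q$ of $\Gamma$.*

*Then $\beta_k(U;\Gamma)=0$ for $k<d+e$.*

*Proof.* Let $Q_i$ and $R_j$ be the quotients along chains in $\Gamma$ and $\Lambda$. The Leray spectral sequence gives
$$\frac{h^k(U,\mathbb Q[Q_i\times R_j])}{|Q_i||R_j|}\le\sum_{p+q=k}\frac{h^p(B,R^qs_*\mathbb Q[Q_i]\otimes\mathbb Q[R_j])}{|Q_i||R_j|}.$$
A term with $q<e$ is at most $C\,h^q(F,\mathbb Q[Q_i])/|Q_i|$, where $C$ counts the cells in a finite model of $B$. It therefore tends to zero as $i\to\infty$, uniformly in $j$. Every other term has $p<d$, and tends to zero as $j\to\infty$ with $i$ fixed.

So the left side tends to zero if $j=j(i)$ increases fast enough. The kernels of $\Gamma\to Q_i\times R_{j(i)}$ form a chain with trivial intersection, so the left side also tends to $\beta_k(U;\Gamma)$. ∎

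The next lemma uses the argument of Boschheidgen and Jaikin-Zapirain [BJ]. We include it because we also need positive characteristic.

**Lemma 2.2.** *Let $\Lambda$ be a residually finite quotient of $\pi_1(M)$, with finite quotients $R_j$ along a chain cofinal among finite-index subgroups. Let $V$ be a representation of $\Lambda$ over a global field $K$, and $L$ a local system of finitely generated free abelian groups. Then*
$$\beta_k(M,L_{\mathbb Q};\Lambda)\le\liminf_j\frac{h^k(M,L\otimes\mathbb Z[R_j]\otimes V)}{|R_j|\dim V}.$$

*Proof.* Fix a basis of $V$ and a finite set of places, including the archimedean ones, outside which $V$ is integral. Let $\mathfrak p$ be a place outside this set, with residue field $\kappa$.

The cellular differentials with coefficients in $L\otimes\mathbb Z[R_j]\otimes V$ have $O(|R_j|)$ rows. Each row has boundedly many nonzero entries, drawn from a fixed finite subset of $K$. By Hadamard's inequality and the product formula, every nonzero minor $\Delta$ satisfies
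$$\operatorname{ord}_{\mathfrak p}(\Delta)\log|\kappa|\le C|R_j|,$$
with $C$ independent of $j$ and $\mathfrak p$. Hence reduction modulo $\mathfrak p$ lowers each rank by at most $C|R_j|/\log|\kappa|$.

For large $j$ the reduction $V_\kappa$ factors through $R_j$, so $\kappa[R_j]\otimes V_\kappa\cong\kappa[R_j]^{\dim V}$. Therefore
$$\begin{aligned}\dim V\cdot h^k(M,L\otimes\mathbb Q[R_j])&\le\dim V\cdot h^k(M,L\otimes\kappa[R_j])\\&\le h^k(M,L\otimes\mathbb Z[R_j]\otimes V)+2C|R_j|/\log|\kappa|.\end{aligned}$$
Divide by $|R_j|\dim V$, let $j\to\infty$, and then let $|\kappa|\to\infty$. ∎

## 3. Vanishing on a base with a period map

The flat connection of a VHS with Hodge metric $h$ is $\nabla=D'+D''$, where $D''=\bar\partial+\theta$ and $D'=\partial_h+\theta^*$. The Griffiths line bundle $\bigotimes_p\det F^p$ has curvature form $i\operatorname{tr}(\theta\wedge\theta^*)\ge0$. This form is positive where the period map is immersive.

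**Proposition 3.1.** *Let $\bar B$ be a projective manifold of dimension $d>0$ carrying a VHS $\mathcal H$ with monodromy group $\Lambda$ and generically immersive period map. There is a nonempty Zariski open set $B_0$ such that, for every nonempty Zariski open $B\subset B_0$ and every VHS $L$ on $B$,*
$$H^k(B,L\otimes\ell^2\Lambda)=0\qquad\text{for }k<d.$$

*Proof.* **Step 1: a function on the cover.** Let $\theta$ be the Higgs field of $\mathcal H$, and put $\omega_0=i\operatorname{tr}(\theta\wedge\theta^*)$. On the $\Lambda$-cover choose a flat frame $e_1,\dots,e_r$ of $\mathcal H$, and set
$$\psi=\sum_j\log|e_1\wedge\dots\wedge e_j|^2 .$$
We claim that, for a constant $C$ depending only on $r$,
$$C^{-1}\omega_0\le i\partial\bar\partial\psi\le C\omega_0,\qquad i\partial\psi\wedge\bar\partial\psi\le C\omega_0.\tag{1}$$

Restrict to a disc, where $\theta=A\,dz$. A flat section $e$ satisfies $\partial_he=-\theta e$ and $\bar\partial e=-\theta^*e$. Thus
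$$\partial_z|e|^2=-2\langle Ae,e\rangle,\qquad \partial_z\partial_{\bar z}\log|e|^2=2\,\frac{|(Ae)^\perp|^2+|(A^*e)^\perp|^2}{|e|^2},$$
where $\perp$ denotes the component orthogonal to $e$. Apply this to the exterior powers of $\mathcal H$. In an orthonormal basis adapted to the flag defined by the $e_j$, we obtain
$$\partial_z\partial_{\bar z}\psi=2\sum_{a,b}|a-b|\,|A_{ab}|^2 .$$
The matrix $A$ is nilpotent, and a diagonal nilpotent matrix is zero. By compactness of the unit sphere in the nilpotent cone, the last sum is comparable to $|A|^2$. This proves (1).

**Step 2: the metric and the weight.** The Griffiths bundle $\mathcal G$ is nef and big. It is therefore the sum of an ample $\mathbb Q$-divisor and a nonzero effective one. Let $B_0$ be the complement of the support of the latter.

Given $B\subset B_0$, blow up outside $B$ so that $E=\bar B\setminus B=\sum_{i=1}^mE_i$ has simple normal crossings. The class $\mathcal G-\sum c_iE_i$ is then ample for a nonempty open set of vectors $(c_i)\in\mathbb R^m_{>0}$. Choose $m$ linearly independent such vectors. With $s_i$ a section defining $E_i$, we get functions
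$$u_j=\sum_ic_{ji}\log|s_i|^2+(\text{a smooth function on }\bar B)<-1$$
such that each $\omega_j=\omega_0+i\partial\bar\partial u_j$ extends to a Kähler form on $\bar B$.

All the $|u_j|$ are comparable to $\tau=|u_1|$. Fix a Hermitian metric $\omega_{\log}$ on $T_{\bar B}(-\log E)$. Since the matrix $(c_{ji})$ is invertible, $\sum_j(\omega_j+i\partial u_j\wedge\bar\partial u_j)$ is comparable to $\omega_{\log}$.

The Higgs field of $L$ is bounded for the local Poincaré metrics, by the Schwarz lemma for period maps (see also [DH, §2.1]). Integrate the formula for $\partial_z|e|^2$ along radii and arcs. This gives $N_0$ such that flat sections of $L$ satisfy
$$|e|_h^2=O(\tau^{N_0})\tag{2}$$
on sectors of bounded angle near $E$.

Fix $N>N_0+3d$ and a small $t>0$ depending only on $C$. Subtract a large constant from the $u_j$ so that $N\sum_j|u_j|^{-1}\le t/(2C)$. On the $\Lambda$-cover $\widetilde B$ of $B$, put
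$$\varphi=-N\sum_j\log(-u_j),\qquad \Psi=t\psi+\varphi,\qquad \omega=i\partial\bar\partial\Psi .$$
We have
$$i\partial\bar\partial\varphi=N\sum_j\Big(\frac{\omega_j-\omega_0}{|u_j|}+\frac{i\partial u_j\wedge\bar\partial u_j}{u_j^2}\Big),$$
and hence, by (1),
$$\omega\ge\frac t{2C}\,\omega_0+N\sum_j\Big(\frac{\omega_j}{|u_j|}+\frac{i\partial u_j\wedge\bar\partial u_j}{u_j^2}\Big).$$
The right side is a complete metric on $B$, since the proper function $\log\tau$ has bounded gradient for it. So $\omega$ is a complete Kähler metric on $\widetilde B$. Moreover, for some constant $C'$,
$$|t\,\partial\psi|_\omega^2\le2C^2t,\qquad\sup|\partial\Psi|_\omega<\infty,\qquad \frac{\omega_{\log}}{C'\tau^{2}}\le\omega\le C'\omega_{\log}.\tag{3}$$

**Step 3: the $L^2$-estimate.** From now on $D'$, $D''$, $\nabla$ and $h$ refer to $L$. Give the pullback of $L$ to $\widetilde B$ the metric $he^\Psi$. Then $D'$ is replaced by $D'_\Psi=D'+\partial\Psi\wedge$, and the curvature is $i[D'_\Psi,D'']=-\omega$.

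For an operator $P$, write $q_P(\eta)^2=\|P\eta\|^2+\|P^*\eta\|^2$. The Bochner–Kodaira–Nakano identity for Higgs bundles [DH, §2.2] gives
$$q_{D''}(\eta)^2=q_{D'_\Psi}(\eta)^2+(d-k)\|\eta\|^2\tag{4}$$
for compactly supported smooth $k$-forms $\eta$.

We remove the non-invariant weight $t\psi$ by conjugation, as in [BC]. For $0<\lambda\le\frac14$, put
$$P=e^{-t\psi/2}(D''+\lambda D')\,e^{t\psi/2}=D''+\lambda D'_\Psi+R\wedge,$$
where
$$R=\tfrac t2(\bar\partial\psi+\lambda\partial\psi)-\lambda\,\partial\Psi .$$
Then $P^2=0$. Since $t$ is small, (3) allows us to choose $\lambda$ so that $|R|_\omega\le\frac14$. For $k<d$, (4) now gives
$$q_P(\eta)\ge q_{D''}(\eta)-\lambda\, q_{D'_\Psi}(\eta)-\tfrac14\|\eta\|\ge\tfrac12\|\eta\|.$$
By completeness this extends to $\operatorname{Dom}P\cap\operatorname{Dom}P^*$. Hörmander's duality argument ([Dem, Ch. VIII], [DH, §3.2]) shows that every $P$-closed $L^2$ form of degree $k<d$ has an $L^2$ primitive. Equivalently, the same is true for $D''+\lambda D'$ with the metric $he^\varphi$.

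Let $T$ multiply $(a,b)$-forms with values in the Hodge component $L^p$ by $\lambda^{a+p}$. This operator and its inverse are bounded. Since $D''$ preserves $a+p$ and $D'$ raises it by one, $T\nabla T^{-1}=D''+\lambda D'$. We conclude:

> $(*)$ Every $\nabla$-closed form of degree $k<d$ on $\widetilde B$ that is $L^2$ for $(\omega,he^\varphi)$ has a primitive that is $L^2$ for $(\omega,he^\varphi)$.

**Step 4: comparison with topology.** The real oriented blow-up of $\bar B$ along the $E_i$ is a compact manifold with corners, with interior $B$. Choose a finite good cover of it and a smooth subordinate partition of unity $(\rho_i)$.

A class in $H^k(B,L\otimes\ell^2\Lambda)$ is given by a Čech cocycle $(c_{i_0\dots i_k})$ of flat sections. Up to sign it is represented by the closed form
$$\eta=\sum c_{i_0\dots i_k}\,\rho_{i_0}\,d\rho_{i_1}\wedge\dots\wedge d\rho_{i_k},$$
which we regard as an $L$-valued form on $\widetilde B$. The $d\rho_i$ are bounded for $\omega_{\log}$. By (2) and (3), the squared norm of $\eta$ for $(\omega,he^\varphi)$ is at most a constant times
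$$\int_B\tau^{N_0+2k-N}\,\omega_{\log}^d .$$
This is finite, because the exponent is less than $-d$.

By $(*)$ and (3), $\eta$ has a primitive that is locally $L^2$ on $B$ as a form with values in $L\otimes\ell^2\Lambda$. The $L^2$ Poincaré lemma holds with Hilbert space coefficients, since it is given by a bounded homotopy operator. So locally $L^2$ forms with locally $L^2$ differential compute $H^*(B,L\otimes\ell^2\Lambda)$, and the class vanishes. ∎

The proposition extends at once to successive extensions of VHS. We will apply it to the following local systems.

**Lemma 3.2.** *Let $s:Y\to S$ be a surjective holomorphic map from a compact Kähler manifold. Let $B\subset S$ and $U\subset Y$ be Zariski open sets, with $B$ smooth and connected, such that $s:U\to B$ is a locally trivial fibration. For a finite covering $U'\to U$, the local systems on $B$ formed by the complex cohomology of the fibres of $U'\to B$ are successive extensions of VHS.*

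*Proof.* By Grauert–Remmert and resolution, $U'$ has a Kähler compactification over $Y$ with simple normal crossing boundary. Over a smaller Zariski open set $B'\subset B$, this compactification and all intersections of boundary components are smooth proper Kähler families. The weight spectral sequence [Del] then gives a filtration by local subsystems on $B'$ whose graded pieces are VHS.

The filtration extends to $B$ because $\pi_1(B')\to\pi_1(B)$ is onto. The graded pieces have trivial local monodromy along $B\setminus B'$, so their period maps extend by Griffiths' removable singularity theorem [Gri, §9]. ∎

## 4. Vanishing on a base with a non-archimedean norm

Let $K_v$ be a non-archimedean local field, with valuation $v$ onto $\mathbb Z$, valuation ring $\mathcal O$, uniformizer $\varpi$ and residue field $\kappa$.

A **split valuation** on a $K_v$-local system $G$ is a family of functions $w_x:G_x\to\mathbb R\cup\{\infty\}$ that locally has the form
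$$w_x\Big(\sum c_ie_i\Big)=\min_i\big(v(c_i)+a_i(x)\big),$$
for a flat frame $(e_i)$ and smooth real functions $a_i$. It has **slopes** $\nu_1,\dots,\nu_r$ if these are global closed 1-forms and the frames can be chosen with $da_i=\nu_i$.

Split valuations pass to direct sums, duals and tensor products. Dualizing negates the slopes, and the slopes of a tensor product are the pairwise sums. A local system defined over $\mathbb Z$ has a split valuation with all slopes zero.

### 4.1. A Morse–Novikov inequality

In rank one, the following is a form of Novikov's inequality.

**Lemma 4.1.** *Let $G$ be a local system on a complex manifold, with a split valuation of slopes $\nu_i$. Assume that each $\nu_i-\nu_j$ is locally the differential of a pluriharmonic function. Let $M$ be a compact domain with smooth boundary. Suppose that each $\nu_i$ has only nondegenerate zeros in $M$ and is positive on an outward vector field along $\partial M$. Then*
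$$h^k(M,G)\le\sum_i\#\{\text{zeros of }\nu_i\text{ in }M\text{ of index }k\}.$$

*Proof.* Let $\mathcal F^t\subset G$ be the sheaf of $\mathcal O$-modules consisting of sections with $w>t$. Then $\varpi\mathcal F^t=\mathcal F^{t+1}$.

The image of $H^k(M,\mathcal F^0)$ spans $H^k(M,G)$, because $M$ is compact and $G=\bigcup_j\varpi^{-j}\mathcal F^0$. This image is also finitely generated. To see this, triangulate $M$. In order of increasing dimension, choose for each simplex a lattice containing all stalks of $\mathcal F^0$ over it and the lattices chosen for its faces. These lattices form a subsheaf of $G$ that contains $\mathcal F^0$ and has finitely generated cohomology.

The image is therefore a lattice. Since $H^k(M,\mathcal F^0)/\varpi$ injects into $H^k(M,\mathcal F^0/\mathcal F^1)$, every subdivision $0=t_0<\dots<t_l=1$ gives
$$h^k(M,G)\le\sum_j\dim_\kappa H^k(M,\mathcal F^{t_{j-1}}/\mathcal F^{t_j}).\tag{5}$$

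Consider two local frames, related by $e_i=\sum_j c_{ij}e'_j$. For $c_{ij}\neq0$, the function
$$\gamma_{ij}=v(c_{ij})+a'_j-a_i$$
is nonnegative and pluriharmonic. By the minimum principle, on each component of the overlap it is either identically zero or everywhere positive. Take a finite cover of $M$ by such charts and shrink it slightly. There is then $\epsilon\in(0,1)$ such that every $\gamma_{ij}$ is locally either identically zero or greater than $\epsilon$.

Define reduced transition matrices as follows. The $(i,j)$ entry is the residue of $\varpi^{-v(c_{ij})}c_{ij}$ where $\gamma_{ij}\equiv0$, and is zero otherwise. The functions $\gamma$ add along the terms of a matrix product, so the reduced matrices satisfy the cocycle condition. They only connect indices for which $a_i$ and $a_j'$ have the same germ modulo $\mathbb Z$.

Consequently the germs of the $a_i$ modulo $\mathbb Z$ form a finite covering $\pi:\widehat M\to M$, with a tautological function $a:\widehat M\to\mathbb R/\mathbb Z$. The reduced matrices define a $\kappa$-local system $\widehat G$ on $\widehat M$. Its fibre at a germ has as basis the $e_i$ having that germ.

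Let $0<t'-t\le\epsilon$. The stalk of $\mathcal F^t/\mathcal F^{t'}$ at $x$ has as basis the $\varpi^be_i$ with $t<b+a_i(x)\le t'$. Transition terms with $\gamma_{ij}>\epsilon$ vanish in this quotient. So $\mathcal F^t/\mathcal F^{t'}$ is the direct image under $\pi$ of $\widehat G|_{a^{-1}(t,t']}$, extended by zero. Hence
$$H^k(M,\mathcal F^t/\mathcal F^{t'})=H^k\big(a^{-1}[t,t'],\,a^{-1}(t);\,\widehat G\big).$$

After adding a constant to $w$, choose the subdivision of mesh at most $\epsilon$ so that the $t_j$ are regular values of $a$ and of its restriction to the boundary. By hypothesis, $a$ has a descending gradient-like field that points inward along $\partial\widehat M$. Thus, up to homotopy, $a^{-1}[t_{j-1},t_j]$ is obtained from $a^{-1}(t_{j-1})$ by attaching one cell for each interior critical point, of dimension equal to its index. Summing in (5) proves the lemma. ∎

### 4.2. Generic slopes do not contribute

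Fix the following data.

* A compact complex torus $A$, and a real vector space $\mathfrak a$ of invariant real 1-forms on $A$ that annihilates no subtorus of positive dimension.
* A connected compact complex manifold $\bar B$ of dimension $d>0$, and a holomorphic map $\alpha:\bar B\to A$.
* A closed analytic set $D\subset A$ whose ideal pulls back to that of a divisor with simple normal crossing support $E$. We require $\alpha$ to be an immersion on $B=\bar B\setminus E$.

We use the same letter for an element of $\mathfrak a$ and its pullback to $\bar B$.

**Proposition 4.2.** *There are a closed cone $\mathcal N\subset\mathfrak a$ of measure zero and a constant $C$ with the following property. If a local system $G$ on $B$ has a split valuation with slopes $\nu_i\in\mathfrak a$, then*
$$h^k(B,G)\le C\,\#\{i:\nu_i\in\mathcal N\}\qquad\text{for }k<d.$$

*Proof.* "Definable" refers to the o-minimal structure $\mathbb R_{\rm an,exp}$; see [vdDM] for stratification and uniform finiteness.

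**Step 1: the cone.** Let $T$ run over $\bar B$ and the connected components of intersections of components of $E$. For $\nu\in\mathfrak a$, the zero set of $\nu|_T$ is complex analytic, because $\nu$ is the real part of a holomorphic form. Let $\Sigma_\nu\subset A$ be the union of the images of these zero sets. We claim that $\Sigma_\nu$ is finite for $\nu$ outside a definable null set.

Write $\nu=\sum t_j\xi_j$ in a basis of $\mathfrak a$. Decompose
$$I_T=\{(x,\nu)\in T\times\mathfrak a:\ (\nu|_T)_x=0\}$$
into finitely many definable $C^2$ strata. Outside a definable null set, $\nu$ is a regular value of the projection of every stratum to $\mathfrak a$. Fix such a $\nu$.

The form $\sum t_j\xi_j$ vanishes on each stratum, and hence so does $\sum dt_j\wedge\xi_j$. Evaluate this 2-form on a lift of $\partial/\partial t_j$ and a vector tangent to the fibre over $\nu$. We find that every $\xi_j$ vanishes on that fibre.

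So $\mathfrak a$ vanishes on the smooth locus of each irreducible component $Z$ of the zero set of $\nu|_T$. It therefore annihilates the subtorus generated by $\alpha(Z)-\alpha(Z)$, and $\alpha(Z)$ is a point. This proves the claim.

Let $\mathcal N$ be the closure of the cone $\{\nu:\Sigma_\nu\text{ is infinite}\}$. It has measure zero, because the closure of a definable null set is null.

**Step 2: a family of exhaustions.** Choose finitely many coordinate balls $\{\rho_b<1\}$ in $A$, where $\rho_b$ is the squared coordinate norm, such that the sets $\{\rho_b<\frac12\}$ cover $A$. Let $f_{bj}$ be finitely many generators of the ideal of $D$ near the $b$-th closed ball.

Fix a definable smooth function $\vartheta:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. For $\frac12<r-\epsilon<r<1$, put
$$\vartheta_b=\vartheta\Big(\frac{\rho_b-r}\epsilon\Big),\qquad\chi_b=\vartheta_b\prod_{b'<b}(1-\vartheta_{b'}),\qquad H_{r,\epsilon}=\sum_b\chi_b\,e^{\rho_b}\sum_j|f_{bj}|^2 .$$
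The $\chi_b$ form a partition of unity. Set $g_{r,\epsilon}=-\log H_{r,\epsilon}\circ\alpha$. In coordinates where $E=\{z_1\cdots z_l=0\}$, we have
$$g_{r,\epsilon}=-\sum_{i\le l}m_i\log|z_i|^2+(\text{smooth}),\qquad m_i\ge1.\tag{6}$$

Given any finite set $\Sigma\subset A$, we can choose $r$ and $\epsilon$ so that each $\vartheta_b$ is identically $0$ or $1$ near each point of $\Sigma$. Then $\log H_{r,\epsilon}$ is strictly plurisubharmonic near $\Sigma$, away from $D$.

Embed $A$ real analytically in a Euclidean space, and let $\ell$ range over the pullbacks to $B$ of linear functions. The forms
$$\nu+\delta\,dg_{r,\epsilon}+d\ell$$
form a definable family with parameters $(\nu,\delta,r,\epsilon,\ell)$. So the number of their nondegenerate zeros on $B$ is bounded by a constant $C$ independent of all parameters.

**Step 3: Morse theory.** Given $G$, let $\Sigma$ be the finite set $\bigcup_{\nu_i\notin\mathcal N}\Sigma_{\nu_i}$. Choose $g=g_{r,\epsilon}$ and an open neighbourhood $\Omega$ of $\Sigma$ such that $i\partial\bar\partial g<0$ on $B\cap\alpha^{-1}(\Omega)$.

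For small $\delta>0$ and $\nu_i\notin\mathcal N$, all zeros of $\nu_i+\delta\,dg$ lie in $\alpha^{-1}(\Omega)$. Indeed, let $x\in\bar B$ be a limit of such zeros as $\delta\to0$, and take coordinates as in (6) centred at $x$. The derivatives of $g$ in the directions $z_{l+1},\dots,z_d$ are bounded. So the restriction of $\nu_i$ to $\{z_1=\dots=z_l=0\}$ vanishes at $x$, which means that $\alpha(x)\in\Sigma$. Fix such a $\delta$.

In coordinates centred at a point of $E$, consider the vector field $\xi=-\sum_{j\le l}|z_j|\,\partial/\partial|z_j|$. As we approach the centre, $dg(\xi)\to2\sum m_j$ and $\nu_i(\xi)\to0$ for every $i$. A partition of unity therefore gives a vector field near $E$ on which $dg$ and all the forms $\nu_i+\delta\,dg$ are positive. For large $R$, the compact domain $M=\{g\le R\}$ is a deformation retract of $B$, and this field points outward along $\partial M$.

Choose $\ell$ small and generic. Since $\alpha$ is an immersion, the forms $\nu_i'=\nu_i+\delta\,dg+d\ell$ have only nondegenerate zeros. They remain positive on the outward field.

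If $\nu_i\notin\mathcal N$, a local primitive of $\nu'_i$ has negative definite Levi form at each zero in $M$. Such a zero has index at least $d$. Otherwise the real Hessian would be nonnegative on a subspace of real dimension greater than $d$, and such a subspace contains a complex line.

Now apply Lemma 4.1 to the valuation $w+\delta g+\ell$. In degrees $k<d$, only the slopes $\nu_i\in\mathcal N$ contribute, and each contributes at most $C$. ∎

**Corollary 4.3.** *Let $V$ be a local system on $B$ over a global field $K$, with monodromy group $\Lambda$. Suppose that, at some finite place $v$, the local system $V\otimes K_v$ has a split valuation whose slopes span $\mathfrak a$. Then $\beta_k(B,L_{\mathbb Q};\Lambda)=0$ for $k<d$ and every local system $L$ of finitely generated free abelian groups.*

*Proof.* Put $V_m=(V\oplus V^\vee)^{\otimes m}$, and let $\epsilon_m$ be the proportion of its slopes that lie in $\mathcal N$. A uniformly chosen slope is a sum of $m$ independent copies of a symmetric random vector whose values span $\mathfrak a$. After division by $\sqrt m$, it converges in law to a nondegenerate Gaussian. Since $\mathcal N$ is a closed null cone, $\epsilon_m\to0$.

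For every finite quotient $R$ of $\Lambda$, Proposition 4.2 gives
$$h^k(B,L\otimes\mathbb Z[R]\otimes V_m)\le C\epsilon_m\operatorname{rank}(L)\,|R|\dim V_m .$$
By Lemma 2.2, $\beta_k(B,L_{\mathbb Q};\Lambda)\le C\epsilon_m\operatorname{rank}(L)$. Let $m\to\infty$. ∎

## 5. The dichotomy

The next lemma combines standard arguments from [Sim] and [E2].

**Lemma 5.1.** *Let $Y\to X$ be a holomorphic map of connected compact Kähler manifolds, with $Y$ visible. After replacing $Y$ by a finite étale cover, there is a representation $\sigma$ of $\pi_1(Y)$ that factors through the image of $\pi_1(Y)$ in $\Gamma$ and is of one of the following types.*

* **(H)** *It underlies a VHS, and its image is infinite, discrete and torsion-free.*
* **(N)** *It is absolutely irreducible over a global field and unbounded at a finite place $v$. Moreover, no finite-index subgroup of its image has a nontrivial $v$-bounded normal subgroup.*

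*Proof.* If the image of $\pi_1(Y)$ in $\Gamma$ has a nonzero homomorphism $\phi$ to $\mathbb Z$, then $\sigma=2^\phi$ is of type (N) over $\mathbb Q$, with $v=2$. We use this twice below.

**Case 1.** Suppose there are a representation $\tau$ of $\pi_1(X)$ over a global field $K$ and an element $\gamma\in\pi_1(Y)$ such that $\tau(\gamma)$ has an eigenvalue that is not a unit at some finite place $v$ of $\bar K$.

After passing to a finite cover and a power of $\gamma$, we may assume that the Zariski closure $H$ of $\tau(\pi_1Y)$ over $\bar K$ is connected. Consider the characters of $H$, together with one nontrivial irreducible representation of each adjoint simple quotient of $H$. Their common kernel on a maximal torus is finite, so their weights generate a finite-index subgroup of its character group. Choose the torus to contain the semisimple part of $\tau(\gamma)$. It follows that, in one of these representations, $\gamma$ has a non-unit eigenvalue.

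If that representation is a character, its valuation gives a nonzero homomorphism to $\mathbb Z$, and we are done. Otherwise call it $\sigma$. It is defined over a finite extension of $K$ and has determinant one.

Suppose that $N$ is a nontrivial bounded normal subgroup of a finite-index subgroup $\Lambda'$ of the image of $\sigma$. By simplicity $N$ is Zariski dense, so it spans the full matrix algebra by Burnside's theorem. Its span over the valuation ring is then a lattice, stable under conjugation by $\Lambda'$. Hence all ratios of eigenvalues of an element of $\Lambda'$ are units. As the determinant is one, the eigenvalues are units. This fails for a power of $\gamma$. So $\sigma$ is of type (N).

**Case 2.** Suppose there is no such pair $(\tau,\gamma)$. Let $\rho$ be a representation of $\pi_1(X)$ of rank $r$ with infinite image on $\pi_1(Y)$.

First, $\rho$ cannot have characteristic $p>0$. Suppose it did, and that a coefficient $z$ of the characteristic polynomial of some $\rho(\gamma)$, with $\gamma\in\pi_1(Y)$, were transcendental over $\mathbb F_p$. By the Nullstellensatz we could specialize $\rho$ over $\mathbb F_p(z)$ to a finite extension of that field. A pole of $z$ would put us in Case 1. So all eigenvalues of elements of $\rho(\pi_1Y)$ would be roots of unity. This group would then be a finitely generated linear torsion group, hence finite.

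We may therefore take $\rho$ to be complex. For $\gamma\in\pi_1(Y)$, the function $\tau\mapsto\operatorname{tr}\tau(\gamma)$ takes algebraic integer values at all $\bar{\mathbb Q}$-points of $\operatorname{Hom}(\pi_1X,GL_r)$. A nonconstant regular function on an irreducible variety omits only finitely many values. So these functions are constant on irreducible components.

Consequently only finitely many characters of $\pi_1(Y)$ arise from complex representations of $\pi_1(X)$ of rank $r$. They take algebraic integer values and form a Galois-stable set. Realize each of them exactly once, by semisimple representations $\tau_1,\dots,\tau_m$ of $\pi_1(X)$.

By [Co], each $\tau_j$ carries a harmonic metric. The flat connections
$$\partial_h+\bar\partial+\zeta\theta+\bar\zeta\theta^*,\qquad|\zeta|=1,$$
vary continuously, so their pullbacks to $Y$ all have the same character. These pullbacks are harmonic, hence semisimple, hence isomorphic. Thus $\tau_j|_Y$ is fixed by the circle action and underlies a VHS [Sim, §4].

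The semisimple representation $\sigma=\bigoplus\tau_j|_Y$ has integer traces, and this forces its image to be discrete. Indeed, choose a basis $g_1,\dots,g_l$ of the algebra spanned by the image, consisting of elements of the image. The trace form on this algebra is nondegenerate. So $g\mapsto(\operatorname{tr}gg_i)_i$ is a linear isomorphism that carries the image into $\mathbb Z^l$.

If the image of $\sigma$ is infinite, Selberg's lemma gives (H) on a finite cover. If it is finite, then the semisimplification of $\rho|_Y$ has finite image. On a finite cover, $\rho(\pi_1Y)$ is then an infinite finitely generated nilpotent group. It surjects onto $\mathbb Z$, which gives (N). ∎

For type (N) we need the following known result.

**Theorem 5.2** (Gromov–Schoen [GS], Eyssidieux [E2]). *Let $V$ be an absolutely irreducible local system over a non-archimedean local field on a compact Kähler manifold $Y$. There is an equivariant, locally Lipschitz, pluriharmonic map from the universal cover of $Y$ to the extended Bruhat–Tits building of $GL(V)$. Outside a proper closed analytic subset of $Y$, this map locally takes values in an apartment.*

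See also [DM, Theorem A and the paragraph following it]. Irreducibility ensures that the monodromy fixes no point at infinity of the building of $PGL(V)$, which is what existence requires. The remaining factor $\mathbb R$ is handled by ordinary Hodge theory.

The extended building is the space of valuations on a fibre of $V$, and an apartment consists of the valuations split by a given basis. So Theorem 5.2 gives a split valuation on a Zariski open set, with pluriharmonic local functions $a_i$.

The elementary symmetric functions of the $\partial a_i$ are bounded, so they extend to holomorphic symmetric differentials on $Y$. The ordered tuples of covectors with these symmetric functions form an analytic space finite over $Y$, the spectral cover. On a Kähler resolution of a dominant component, the $\partial a_i$ become global holomorphic 1-forms. There the valuation has slopes, and they are real parts of global holomorphic 1-forms.

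## 6. Proofs of the main results

### Proof of Theorem D

We argue by induction on $n=\dim Y$. There is nothing to prove if $n\le c$. So assume $n>c$, in which case $Y$ itself is visible. By duality, the assertion is that $\beta^c_k(U;\Gamma)=0$ for $k>n+c$.

**Two reductions.** First, we may replace $U$ by any smaller nonempty Zariski open set $U'$. Indeed, stratify $U\setminus U'$ into finitely many connected smooth pieces $Z$. Each is Zariski open in a Kähler resolution of its closure and satisfies the hypothesis with the same $c$. The exact sequences for compact supports give
$$\beta_k^c(U;\Gamma)\le\beta_k^c(U';\Gamma)+\sum_Z\beta^c_k(Z;\Gamma),$$
and the last sum vanishes for $k>n+c$ by induction.

Second, we may replace $Y$ by a compact Kähler manifold $Y'$ that is generically finite and surjective over $Y$. To do so, shrink $U$ until its preimage $U'$ is finite étale over it. The hypothesis passes to $U'$, since a generically finite surjection of compact manifolds has image of finite index on fundamental groups. By transfer, $\beta_k(U;\Gamma)\le\beta_k(U';\Gamma)$.

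We may thus assume that $Y$ carries a representation $\sigma$ as in Lemma 5.1. In type (N) we also pass to the spectral cover, which preserves that type. Let $\Lambda$ be the image of $\sigma$. Replace $\Gamma$ by the image of $\pi_1(Y)$, so that $\Gamma$ maps onto $\Lambda$.

In each type we will construct a surjection $s:Y\to S$ with connected fibres, where $d=\dim S>0$. For a sufficiently small Zariski open $B\subset S$, we replace $U$ by $U\cap s^{-1}(B)$. Resolution, generic smoothness and Ehresmann's theorem make $s:U\to B$ a locally trivial fibration. Its fibre $F$ is a nonempty Zariski open set in a smooth fibre of $Y\to S$. By induction,
$$\beta_q(F;\Gamma)=0\qquad\text{for }q<n-d-c.$$
By Lemma 2.1, it then suffices to show that $\sigma$ factors through $\pi_1(B)$ and that
$$\beta_p(B,R^qs_*\mathbb Q[Q];\Lambda)=0\qquad\text{for }p<d,\tag{7}$$
for all $q$ and all finite quotients $Q$ of $\Gamma$.

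**Type (H).** The group $\Lambda$ acts freely and properly on the period domain $\mathcal D$. The period map $Y\to\Lambda\backslash\mathcal D$ is nonconstant, since $\Lambda$ is infinite. Let $s:Y\to S$ be its Stein factorization.

A resolution $\bar B$ of $S$ carries a VHS that induces $\sigma$ and has generically immersive period map. Its Griffiths bundle is semipositive, and positive on a dense Zariski open set. So $\bar B$ is Moishezon by Siu's theorem [Siu], and we may choose it to be projective.

Take $B$ inside the set $B_0$ of Proposition 3.1 and inside the locus where $\bar B\to S$ is an isomorphism. Then Lemma 3.2 and Proposition 3.1 give (7).

**Type (N).** After shrinking $U$, the local system of $\sigma$ over $K_v$ has a split valuation on $U$ whose slopes are real parts of holomorphic 1-forms on $Y$. Let $\mathfrak a$ be their real span. It is nonzero, for otherwise the monodromy would preserve a valuation and so be bounded.

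Let $A$ be the quotient of $\operatorname{Alb}(Y)$ by the largest subtorus annihilated by $\mathfrak a$. Then $\mathfrak a$ descends to $A$ and annihilates no positive-dimensional subtorus of $A$. Let $Y\xrightarrow{s}S\to A$ be the Stein factorization of the nonconstant map $Y\to A$.

Since $S\to A$ is finite, we can take $B$ to be the complement of the preimage of an analytic set $D\subset A$, with $B$ smooth and immersed in $A$. A log resolution $\bar B\to S$ of the ideal of $D$ then provides the data of §4.2.

The slopes vanish along the fibres of $s$, so parallel transport along a fibre preserves the valuation. Hence $\sigma(\pi_1F)$ is a bounded normal subgroup of $\Lambda$, and it is trivial by (N). The local system and its valuation therefore descend to $B$. Local sections of $s$ show that the descended valuation is split, with the same slopes.

Apply Corollary 4.3 with $L=R^qs_*\mathbb Z[Q]/\text{torsion}$. This gives (7) and completes the induction. ∎

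### Proof of Theorem B

Stratify $X$ into finitely many connected smooth Zariski locally closed sets $Z$ such that the local fibre dimension $\dim_x\mu^{-1}(\mu(x))$ has a constant value $c_Z$ for $x\in Z$. Then $\dim Z+c_Z\le\dim(X\times_SX)$.

A non-visible subvariety meeting $Z$ lies in a fibre of $\mu$, so it has dimension at most $c_Z$. Theorem D, applied to a resolution of $\bar Z$, gives $\beta_k^c(Z;\Gamma)=0$ for $k>\dim Z+c_Z$. Summing over the strata gives $\beta_k(X;\Gamma)=0$ for $k>\dim(X\times_SX)$. Poincaré duality gives the other range. For the last assertion, take $\mu=\mathrm{id}$. ∎

### Proof of Theorem A

By Malcev's theorem $\Gamma=\pi_1(X)$. Suppose that a positive-dimensional subvariety $Z$ is not visible. Since $\pi_1(X)$ has a faithful representation, a finite cover $Z'$ of a resolution of $Z$ lifts to the contractible space $\widetilde X$. The Kähler class then pulls back to zero on $Z'$. This is impossible, since its top power has positive integral there. So all positive-dimensional subvarieties are visible, and Theorem B applies. ∎

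### Proof of Corollary C

Let $X_i\to X$ be the finite covers along a chain in $\Gamma$, of degrees $d_i$. By Theorem B and the Hodge decomposition, $h^{p,q}(X_i)=o(d_i)$ for $p+q\ne n$. Holomorphic Euler characteristics are multiplicative in finite étale covers, so
$$(-1)^{n-p}\chi(X,\Omega_X^p)=\lim_i\frac{h^{p,n-p}(X_i)}{d_i}\ge0 .$$
Hence $(-1)^n\chi_{\rm top}(X)=\sum_p|\chi(X,\Omega^p_X)|$. The Hodge index theorem gives $\operatorname{sign}(X)=\sum_p\chi(X,\Omega_X^p)$, and the second inequality follows. ∎
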